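\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\qlb}{\mathrm{QLB}}
\newcommand{\lb}{\mathrm{LB}}
\newcommand{\itlb}{\mathrm{ITLB}}
\newcommand{\sort}{\textsc{Sort}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\bra}[1]{\langle #1\vert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\Fid}{Fid}
\DeclareMathOperator{\arcosh}{arcosh}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{The strong converse exponent\\ of quantum sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the probability with which a quantum algorithm can find an unknown linear extension of an $n$-element poset, as a function of the number of comparisons. Let $M$ be the number of linear extensions. For every poset and every $r<1/(2\pi)$, we prove that $r\ln M$ comparisons give success probability at most $M^{-c(r)}$, where $c(r)>0$ and $c(r)\to1/2$ as $r\to0$. Both $1/(2\pi)$ and $1/2$ are best possible. For all posets with $\ln M=\omega(n)$, including standard sorting, we determine the exact exponent for every $r>0$. This extends a bounded-error result of Cardinal, Joret, and Roland on series-parallel posets.
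\end{abstract}

\section{Introduction}

Let $P$ be a poset on $[n]=\{1,\dots,n\}$, and let $\Delta(P)$ be the set of its \emph{linear extensions}, the permutations $\sigma$ with $\sigma(i)\le\sigma(j)$ whenever $i\le_Pj$. In \emph{sorting under partial information}, or $\sort_P$, an algorithm that knows $P$ must recover a hidden $\sigma\in\Delta(P)$ by comparing pairs of ranks $\sigma(i),\sigma(j)$. Standard sorting is the case of an antichain. The problem was introduced by Fredman~\cite{F76}, and Kahn and Saks~\cite{KS84} showed that its classical complexity has the order of the \emph{information-theoretic lower bound}
\[
\itlb(P):=\ln|\Delta(P)|.
\]

We work with quantum decision trees~\cite{BW02}. In this model, H\o yer, Neerbek, and Shi~\cite{HNS02} proved that standard sorting with error $\eps$ takes at least $(1-2\sqrt{\eps(1-\eps)})\frac{n}{2\pi}(H_n-1)$ comparisons, where $H_n$ is the $n$-th harmonic number. Their companion bound for exact ordered search was recently matched by Carolan and Childs~\cite{CC26}. Yao~\cite{Y04} proved a bounded-error lower bound $c\cdot\itlb(P)-c'n$ for every $P$, and conjectured that the linear term can be dropped. Cardinal, Joret, and Roland confirmed this for series-parallel posets, and for a somewhat larger class.

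\begin{theorem}[Cardinal, Joret, and Roland~\cite{CJR19}]\label{thm:cjr}
For series-parallel $P$, the bounded-error quantum query complexity of $\sort_P$ is $\Omega(\itlb(P))$.
\end{theorem}

The classical counting argument says more than this: $T$ comparisons succeed with probability at most $2^T/|\Delta(P)|$. Such an exponential decay below the threshold is called a \emph{strong converse}. We look for its quantum counterpart. Let $p_P(T)$ be the largest $p$ such that some quantum algorithm making at most $T$ comparisons is correct with probability at least $p$ on every $\sigma\in\Delta(P)$. Our first result removes both the restriction on $P$ and the restriction on the error from Theorem~\ref{thm:cjr}.

\begin{theorem}\label{thm:all}
For every $0<r<1/(2\pi)$ there is $c(r)>0$ such that, for every poset $P$,
\[
T\le r\cdot\itlb(P)\quad\Longrightarrow\quad p_P(T)\le|\Delta(P)|^{-c(r)}.
\]
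Moreover, one can take $c(r)\to1/2$ as $r\to0$.
\end{theorem}

In particular, $(\frac1{2\pi}-o(1))\itlb(P)$ comparisons are needed even to succeed with probability $|\Delta(P)|^{-o(1)}$. This contains Yao's conjecture.

Our second result gives the exact exponent, poset by poset, as soon as $\itlb(P)$ is superlinear. Define
\[
E(r):=\frac1\pi\arccos(2\pi r)-2r\arcosh\frac1{2\pi r}\qquad\text{for }0<r<\frac1{2\pi},
\]
and $E(r):=0$ for $r\ge1/(2\pi)$.

\begin{theorem}\label{thm:exact}
Fix $r>0$. Along any sequence of posets with $\itlb(P)/n\to\infty$,
\[
p_P\big(\lfloor r\cdot\itlb(P)\rfloor\big)=|\Delta(P)|^{-E(r)+o(1)}.
\]
\end{theorem}

The function $E$ decreases from $1/2$ to $0$ on $(0,\frac1{2\pi})$, so neither constant in Theorem~\ref{thm:all} can be improved. The limit $1/2$ separates the quantum and classical models. With $o(n\log n)$ comparisons, a quantum algorithm can sort with probability $(n!)^{-1/2-o(1)}$, while a classical one achieves only $(n!)^{-1+o(1)}$.

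Section~\ref{sec:ent} collects the facts on posets that we need. In Section~\ref{sec:adv} we construct a multiplicative version of the adversary used in~\cite{HNS02,Y04,CJR19}. Section~\ref{sec:all} proves Theorem~\ref{thm:all}. Section~\ref{sec:alg} gives a matching algorithm and proves Theorem~\ref{thm:exact}.

\section{Entropy and gaps in linear extensions}\label{sec:ent}

Let $m(P)$ be the number of elements outside a longest chain. Grouping the elements by height gives $n-m(P)$ antichains that can be ordered independently. Since $k!\ge2^{k-1}$,
\begin{equation}\label{eq:m}
m(P)\le\log_2|\Delta(P)|.
\end{equation}

\paragraph*{Partial order entropy.}
The \emph{chain polytope} $\C(P)$ consists of the $z\in\mathbb R_{\ge0}^n$ whose coordinates sum to at most $1$ on each chain. Its volume is $|\Delta(P)|/n!$~\cite{S86}. The entropy bound of Kahn and Kim is
\[
\lb(P):=\max_{z\in\C(P)}\sum_i\ln(nz_i).
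\]

\begin{theorem}[Kahn and Kim~\cite{KK95}, Cardinal et al.~\cite{CFJJM13}]\label{thm:kk}
$\itlb(P)\le\lb(P)\le2\cdot\itlb(P)$.
\end{theorem}

Fix a maximizer $z$ and let $\lambda_i:=nz_i$. The box with corners $0$ and $z$ lies in $\C(P)$, and $n^n/n!\le e^n$, so
\begin{equation}\label{eq:lbn}
\sum_i\ln\lambda_i=\lb(P)\le\itlb(P)+n.
\end{equation}
Moving $z$ towards the indicator vector of an antichain cannot increase the objective. Hence
\begin{equation}\label{eq:anti}
\sum_{i\in A}1/\lambda_i\le1\qquad\text{for every antichain }A.
\end{equation}
In particular, $\lambda_i\ge1$ for all $i$.

\paragraph*{Gaps.}
Let $d_i(\sigma):=\sigma(i)-\max_{j<_Pi}\sigma(j)$, an empty maximum being $0$. For uniform $\sigma\in\Delta(P)$, set
\[
h_i:=\E\big[H_{d_i(\sigma)-1}\big],\qquad\qlb(P):=\sum_ih_i.
\]
The sum $\qlb(P)$ is the adversary bound studied in~\cite{CJR19}. Like~\cite{Y04,CJR19}, we analyze it in a continuous model.

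Add to $P$ a top element $n+1$. Let $\mathcal K_\sigma\subset\mathbb R^{n+1}$ be the cone
\[
0<x_{\sigma^{-1}(1)}<\dots<x_{\sigma^{-1}(n)}<x_{n+1},
\]
and let $X$ have density $e^{-x_{n+1}}/|\Delta(P)|$ on $\bigcup_{\sigma\in\Delta(P)}\mathcal K_\sigma$. The cone containing $X$ is uniform, and given this cone the $n+1$ spacings are independent exponentials of mean $1$. Put $Z_i:=X_i-\max_{j<_Pi}X_j$ and $\phi_i(u):=\Pr[Z_i>u]$. For $i\le n$, the gap $Z_i$ is a sum of $d_i(\sigma)$ spacings. So $\phi_i(u)=\E\sum_{0\le k<d_i(\sigma)}e^{-u}u^k/k!$, and
\begin{equation}\label{eq:h}
h_i=\int_0^\infty\frac{\phi_i(u)-e^{-u}}{u}\,du.
\end{equation}

\begin{lemma}\label{lem:qlb}
$\qlb(P)\ge\itlb(P)$.
\end{lemma}
\begin{proof}
The map $X\mapsto Z$ is Stanley's transfer map~\cite{S86}. Up to null sets it is a volume-preserving bijection onto the positive orthant, and $X_{n+1}$ is the largest sum of the $Z_i$ along a chain. This is a convex function of $Z$, so $Z$ has a log-concave density. By Pr\'ekopa's theorem, each $\phi_i$ is log-concave.

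Let $\mu_i:=\E Z_i$, so that $\mu_{n+1}=1$. The differential entropy of $Z$ is $\itlb(P)+n+1$, and that of $Z_i$ is at most $1+\ln\mu_i$. By subadditivity, $\itlb(P)\le\sum_{i\le n}\ln\mu_i$.

We finish with a classical comparison to the exponential law (see~\cite{KPB61}). Since $\phi_i$ is log-concave and $\phi_i(0)=1$, the function $\phi_i(u)-e^{-u/\mu_i}$ is first nonnegative and then nonpositive. Its integral is zero, so its integral against $1/u$ is nonnegative. By~\eqref{eq:h}, $h_i\ge\int_0^\infty(e^{-u/\mu_i}-e^{-u})\,du/u=\ln\mu_i$.
\end{proof}

When $n$ is much larger than $\itlb(P)$, we will need almost all of this bound to come from few elements.

\begin{lemma}\label{lem:few}
(a) If $[n]\setminus F$ is a chain, then $\sum_{i\in F}h_i\ge\itlb(P)-|F|$.

(b) For every $\eta\in(0,1)$ there is $F\subseteq[n]$ with
\[
|F|\le\frac3\eta\,\itlb(P)\qquad\text{and}\qquad\sum_{i\in F}h_i\ge\Big(1-\frac1{\ln(1/\eta)}\Big)\itlb(P).
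\]
\end{lemma}
\begin{proof}
A chain $c_1<_P\dots<_Pc_k$ cuts the other elements of $\sigma$ into $k+1$ segments, the $a$-th lying just below $c_a$ for $a\le k$. Let $\nu_a$ be the expected size of segment $a$. Then $h_{c_a}\le\E[d_{c_a}-1]\le\nu_a$ and $\sum_a\nu_a=n-k$. With Lemma~\ref{lem:qlb}, this gives (a).

For (b), take a longest chain, let $D:=\{a\le k:\nu_a\le\eta\}$, and let $F:=[n]\setminus\{c_a:a\in D\}$. Then $|F|\le(1+1/\eta)m(P)\le3\,\itlb(P)/\eta$ by~\eqref{eq:m}. It remains to show that
\begin{equation}\label{eq:thin}
\ln(1/\eta)\sum_{a\in D}\nu_a\le\itlb(P).
\end{equation}
Assign the elements outside the chain to segments \emph{independently}, each with the distribution that it has under uniform $\sigma$. Let $N_a$ count the elements assigned to segment $a$, so that $\E N_a=\nu_a$.

Every possible value of the vector $N$ is realized by a linear extension. Indeed, the relations of an element with the chain allow it an interval of segments, and both ends of this interval are monotone along $P$. So if $j<_Pj'$ and $j$ has a later segment than $j'$, we may exchange their segments. For a fixed $\sigma_0\in\Delta(P)$, each exchange increases $\sum_j\sigma_0(j)\cdot\mathrm{segment}(j)$, so the process stops. We then order each segment by $\sigma_0$.

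Hence the Shannon entropy of $N$ is at most $\itlb(P)$. On the other hand, a union bound over the contents of the segments in $D$ shows that each value $(n_a)$ has probability at most $\prod_{a\in D}\nu_a^{n_a}\le\eta^{\sum_{a\in D}n_a}$. This gives~\eqref{eq:thin}.
\end{proof}

\section{Quantum sorting with small success probability}\label{sec:adv}

\paragraph*{The multiplicative adversary bound.}
We use the following form of the multiplicative adversary method~\cite{Sp08,LR13}. A \emph{$\Lambda$-adversary} for $P$, where $\Lambda\ge1$, is a family of nonzero vectors $v_\sigma$ in a Hilbert space, indexed by a nonempty subset of $\Delta(P)$, with the following property. For all $i\ne j$ there is a linear operator $O_{ij}$ on their span such that
\[
O_{ij}v_\sigma=\sgn(\sigma(i)-\sigma(j))\,v_\sigma,\qquad\norm{O_{ij}}^2\le\Lambda.
\]
The \emph{value} of the adversary is $\ln\big(\norm{\sum_\sigma v_\sigma}^2/\sum_\sigma\norm{v_\sigma}^2\big)$.

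\begin{lemma}\label{lem:madv}
If $P$ has a $\Lambda$-adversary of value $v$, then $p_P(T)\le\Lambda^Te^{-v}$.
\end{lemma}
\begin{proof}
Consider an algorithm with final states $U_\sigma\ket0$, orthogonal output projections $\Pi_\sigma$, and success probabilities $p_\sigma\ge p>0$. The vectors $\theta_\sigma:=\Pi_\sigma U_\sigma\ket0/p_\sigma$ are orthogonal, with $\norm{\theta_\sigma}^2=1/p_\sigma$ and $\bra0U_\sigma^{-1}\theta_\sigma=1$.

Start from $\sum_\sigma v_\sigma\otimes\theta_\sigma$ and undo the algorithm step by step. An input-independent unitary preserves the norm. In the phase basis, a query acts as a direct sum of operators $\pm I$ and $\pm O_{ij}$, so it multiplies the squared norm by at most $\Lambda$. Applying $\bra0$ at the end leaves $\sum_\sigma v_\sigma$. Thus $\norm{\sum_\sigma v_\sigma}^2\le\Lambda^T\sum_\sigma\norm{v_\sigma}^2/p$.
\end{proof}

\paragraph*{An adversary.}
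For $0<\alpha<1/2$ and $F\subseteq[n]$, let
\[
\Lambda_\alpha:=\frac{1+\sin\pi\alpha}{1-\sin\pi\alpha}=\tan^2\Big(\frac\pi4+\frac{\pi\alpha}2\Big),\qquad
\norm f_F^2:=\int_{\mathbb R^{n+1}}|\hat f(\xi)|^2\prod_{i\in F}|\xi_i|^{-\alpha}\,d\xi,
\]
where $\hat f$ is the unitary Fourier transform. The next lemma takes the place of Hilbert's inequality in~\cite{HNS02}. It is proved in Appendix~\ref{app:mult}.

\begin{lemma}\label{lem:mult}
For $f\in L^2(\mathbb R^{n+1})$ and $i\ne j$, we have $\norm{\sgn(x_i-x_j)f}_F^2\le\Lambda_\alpha\norm f_F^2$.
\end{lemma}

\begin{lemma}\label{lem:value}
For every $P$, $F\subseteq[n]$, and $0<\alpha<1/2$, there is a $\Lambda_\alpha$-adversary of value at least
\[
\alpha\sum_{i\in F}h_i-\frac{|F|}2\ln\frac1{\cos\pi\alpha}.
\]
\end{lemma}
\begin{proof}
Let $v_\sigma(x):=e^{-x_{n+1}/2}$ on $\mathcal K_\sigma$ and $v_\sigma(x):=0$ elsewhere. We use the norm $\norm\cdot_F$. The condition on $O_{ij}$ is Lemma~\ref{lem:mult}.

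We first bound each $\norm{v_\sigma}_F$. For $k\in[n+1]$, put $\eta_k:=\xi_{n+1}+\sum_{i\le n:\,\sigma(i)\ge k}\xi_i$. Integrating over the spacings gives
\[
|\hat v_\sigma(\xi)|^2=\prod_{k=1}^{n+1}\frac1{2\pi(1/4+\eta_k^2)}.
\]
Under this probability density, the $\eta_k$ are independent Cauchy variables of scale $1/2$. Thus $\xi_i=\eta_{\sigma(i)}-\eta_{\sigma(i)+1}$ is standard Cauchy, and $\E|\xi_i|^{-2\alpha}=1/\cos\pi\alpha$. The $\xi_i$ with $\sigma(i)$ even are independent, and so are those with $\sigma(i)$ odd. Cauchy--Schwarz between these two groups yields
\begin{equation}\label{eq:cell}
\norm{v_\sigma}_F^2\le(\cos\pi\alpha)^{-|F|/2}.
\end{equation}

Now let $g:=\sum_\sigma v_\sigma$, and let $\xi$ have density $|\hat g|^2/|\Delta(P)|$. For $u>0$ and $i\le n$, Plancherel's theorem gives
\[
\E\cos(u\xi_i)=\frac1{|\Delta(P)|}\int g(x)\,g(x-u\mathbf e_i)\,dx=\phi_i(u),
\]
because $X_i$ can be lowered by $u$ without violating a constraint exactly when $Z_i>u$. For $\delta>0$ we have
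\[
-\tfrac12\ln(\xi_i^2+\delta^2)=\int_0^\infty\frac{e^{-\delta u}\cos(u\xi_i)-e^{-u}}u\,du,
\]
and the expectation can be taken inside since $1-\cos\ge0$. By Jensen's inequality,
\[
\frac{\norm g_F^2}{|\Delta(P)|}\ge\E\prod_{i\in F}(\xi_i^2+\delta^2)^{-\alpha/2}
\ge\exp\Big(\alpha\sum_{i\in F}\int_0^\infty\frac{e^{-\delta u}\phi_i(u)-e^{-u}}u\,du\Big).
\]
Let $\delta\to0$, and use~\eqref{eq:h} and~\eqref{eq:cell}.
\end{proof}

\paragraph*{Discussion.}
With $F=[n]$, Lemmas~\ref{lem:qlb}, \ref{lem:madv}, and~\ref{lem:value} give, for all $P$, $T$, and $\alpha$,
\begin{equation}\label{eq:master}
p_P(T)\le\Lambda_\alpha^T\,|\Delta(P)|^{-\alpha}\,(\cos\pi\alpha)^{-n/2}.
\end{equation}
This is enough for the upper bound in Theorem~\ref{thm:exact}. The last factor plays the same role as the linear term in Yao's bound, and we have to get rid of it to prove Theorem~\ref{thm:all}.

\section{A proof of the strong converse for all posets}\label{sec:all}

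Near the threshold we can take $\alpha$ small and use Lemma~\ref{lem:few}. For exponents close to $1/2$ we need a second adversary. It treats the elements with bounded $\lambda_i$ separately, and relies on the factor $2$ in Theorem~\ref{thm:kk}.

\begin{lemma}\label{lem:half}
For every $\eps>0$ there is $\Lambda$ such that every poset $P$ has a $\Lambda$-adversary of value at least $(1/2-\eps)\lb(P)$.
\end{lemma}
\begin{proof}
Write $\lb$ for $\lb(P)$. It suffices to reach $(1/2-O(\eps))\lb$, with an absolute implied constant, when $1/\eps\ge4$ is an integer.

We use the interval representation of the entropy, as in~\cite{CFJJM13}. Let $a_i$ be the largest $\lambda$-weight of a chain strictly below $i$, and let $I_i:=(a_i,a_i+\lambda_i)\subseteq(0,n)$. If $i<_Pj$, then $I_i$ lies to the left of $I_j$. So by~\eqref{eq:anti}, the function $\sum_i\mathbf1_{I_i}/\lambda_i$ is at most $1$. Its integral is $n$, hence
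\begin{equation}\label{eq:density}
\sum_i\mathbf1_{I_i}/\lambda_i=1\quad\text{almost everywhere on }(0,n).
\end{equation}

Let $L_0:=e^{1/\eps}$ and $L_{j+1}:=L_j^{1/\eps}$. For some $j<1/\eps$, the elements with $L_j<\lambda_i\le L_{j+1}$ contribute at most $\eps\lb$ to $\sum_i\ln\lambda_i$. Set $L:=L_j$ and $L':=L_{j+1}$. Call $i$ \emph{long} if $\lambda_i>L'$, and \emph{short} otherwise. Let $F$ be the set of long elements, $n':=n-|F|$, and $m_1:=|\{i:\lambda_i>L\}|$. Then
\begin{equation}\label{eq:small}
|F|\le m_1\le\eps\lb,\qquad|F|\ln L\le\eps\lb.
\end{equation}

\emph{Short elements.} Define a poset $S$ on the short elements by $i<_Sj$ if $a_i+\min(\lambda_i,L)\le a_j$. It extends the order induced by $P$. The point with coordinates $\min(\lambda_i,L)/n$ lies in $\C(S)$, and $n'\ln(n/n')\le|F|$. By Theorem~\ref{thm:kk},
\begin{equation}\label{eq:S}
\itlb(S)\ge\tfrac12\lb(S)\ge\tfrac12\sum_{i\notin F}\ln\lambda_i-O(\eps)\lb.
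\end{equation}
The intervals $I_j$ of the elements incomparable with $i$ in $S$ all meet $I_i$, so they lie in a common segment of length $3L'$. By~\eqref{eq:density}, there are at most $3L'$ of them. Consequently $S$ has at most $3L'm(S)$ incomparable pairs.

Let $\delta:=\eps/L'$. For $\rho\in\Delta(S)$, let $w_\rho$ be the tensor product, over these pairs, of the unit vectors $(\sqrt{1-\delta},\pm\sqrt\delta)$, where the sign records the order of the pair in $\rho$. Looking only at the first coordinate of $\sum_\rho w_\rho$ and using~\eqref{eq:m}, the value of this family is at least
\begin{equation}\label{eq:w}
\itlb(S)+3L'm(S)\ln(1-\delta)\ge(1-O(\eps))\itlb(S).
\end{equation}
The two vectors used for a pair form a basis with condition number at most $\delta^{-1/2}$. So if $|\chi|\le1$ and $\chi(\rho)$ depends on at most $3L'$ pairs, then $w_\rho\mapsto\chi(\rho)w_\rho$ defines an operator $M_\chi$ of norm at most $\delta^{-3L'/2}$.

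\emph{Long elements.} Let $s_1\le\dots\le s_{n'}$ be the numbers $a_i$ of the short elements, and call their indices \emph{slots}. Represent slot $k$ by the point $s_k$, and a long element $i$ by the interval $J_i:=(a_i+L,a_i+\lambda_i-L)$, whose length is at least $\lambda_i/2$. Let $Q$ be the resulting left-to-right partial order, with the slots forming a chain.

The points $s_k$ cut $(0,n)$ into segments of lengths $t_0,\dots,t_{n'}$. Beyond distance $L$ from its left end, a segment meets only intervals $I_i$ with $\lambda_i>L$. Hence $\sum_k(t_k-L)_+\le m_1$ by~\eqref{eq:density}. Almost every point of $\prod_{i\in F}J_i$ determines a linear extension of $Q$. An extension with $N_k$ long elements in segment $k$ comes from a set of volume at most
\[
\prod_k\frac{t_k^{N_k}}{N_k!}\le\prod_k(2L)^{N_k}e^{2(t_k-L)_+}\le(2L)^{|F|}e^{2m_1},
\]
where for $t_k>2L$ we bound the factor by $e^{t_k}$. By~\eqref{eq:small}, it follows that $\itlb(Q)\ge\sum_{i\in F}\ln\lambda_i-O(\eps)\lb$.

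Apply Lemmas~\ref{lem:few}(a) and~\ref{lem:value} to $Q$ and $F$, with $\alpha=1/2-\eps$. Since $1/\cos\pi\alpha\le L$, we obtain a $\Lambda_\alpha$-adversary $(v_\tau)_{\tau\in\Delta(Q)}$ of value at least
\begin{equation}\label{eq:Q}
\tfrac12\sum_{i\in F}\ln\lambda_i-O(\eps)\lb.
\end{equation}

\emph{The product.} Given $\tau\in\Delta(Q)$ and $\rho\in\Delta(S)$, put each short element $j$ in slot $\rho(j)$ of $\tau$. Every short $j'$ with $a_{j'}\le a_j-L$ precedes $j$ in $\rho$, and every short $j'$ with $a_{j'}\ge a_j+L$ follows it. Therefore $|s_{\rho(j)}-a_j|<L$. The margins in $J_i$ now ensure that the resulting order extends $P$. Distinct pairs $(\tau,\rho)$ give distinct orders, and we attach to each the vector $v_\tau\otimes w_\rho$.

A comparison of two long elements acts as $O_{ij}\otimes I$, and a comparison of two short elements as some $I\otimes M_\chi$. A comparison of a long $i$ with a short $j$ acts as $\sum_kO_{ik}\otimes M_{\mathbf1[\rho(j)=k]}$, where $k$ ranges over the at most $3L'+1$ possible slots of $j$. All these norms are bounded in terms of $\eps$ alone. Values add under tensor products, so~\eqref{eq:S}, \eqref{eq:w}, and~\eqref{eq:Q} finish the proof.
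\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $T\le r\cdot\itlb(P)$. Lemmas~\ref{lem:few}(b), \ref{lem:madv}, and~\ref{lem:value} give $p_P(T)\le|\Delta(P)|^{-c}$ with
\[
c=\alpha\Big(1-\frac1{\ln(1/\eta)}\Big)-r\ln\Lambda_\alpha-\frac3{2\eta}\ln\frac1{\cos\pi\alpha}.
\]
Choose $\eta$ with $1/\ln(1/\eta)<1-2\pi r$. As $\alpha\to0$ we have $\ln\Lambda_\alpha=2\pi\alpha+O(\alpha^3)$ and $\ln\cos\pi\alpha=O(\alpha^2)$, so $c>0$ for small $\alpha$.

By Lemmas~\ref{lem:madv} and~\ref{lem:half} and Theorem~\ref{thm:kk}, we may also take $c=1/2-\eps-r\ln\Lambda(\eps)$ for any $0<\eps<1/2$. This gives the limit as $r\to0$.
\end{proof}

\section{A matching algorithm}\label{sec:alg}

We run an ordered search on the difference of two elements, for many disjoint pairs in parallel. The pairing is kept in superposition and is changed between queries. This lets us locate both members of each pair at the cost of one search.

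\paragraph*{Locating pairs.}
In the \emph{location problem}, we must output two hidden strings $x,y\in\{0,\dots,K-1\}^N$. The allowed queries are ``$x_i\ge y_j$?'', ``$x_i\le b$?'', and ``$y_j\le b$?''.

Let $V:=\mathbb C^K$, with Fourier basis $f_\xi:=K^{-1/2}\sum_xe^{2\pi\ii\xi x/K}\ket x$ for $\xi\in\mathbb Z_K$. On $V\otimes V$, define
\[
C\ket{x,y}:=(-1)^{\mathbf1[x<y]}\ket{x,y},\qquad\Theta\ket{x,y}:=e^{\pi\ii(x-y)/K}\ket{x,y},\qquad A:=\Theta C.
\]
The diagonal entries of $A$ depend only on $x-y$ modulo $K$. Summing a geometric series,
\begin{equation}\label{eq:A}
A(f_\xi\otimes f_\zeta)=\sum_{d\in\mathbb Z_K}\frac{e^{\pi\ii(d-1/2)/K}}{\ii K\sin(\pi(d-1/2)/K)}\,f_{\xi+d}\otimes f_{\zeta-d}.
\end{equation}
In particular, $A$ preserves the span of the vectors $e_\xi:=f_\xi\otimes f_{-\xi}$. For $t\ge1$, a \emph{$t$-step state} is a vector
\[
\psi=\sum_\xi\psi_\xi e_\xi=U_tA\cdots U_1Ae_0,
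\]
where the $U_j$ are contractions that are diagonal in the basis $(e_\xi)$. These are subnormalized versions of the translation-invariant search algorithms of Farhi et al.~\cite{FGGS99}. The \emph{spread} of $\psi$ is $\spr(\psi):=(\sum_\xi|\psi_\xi|^{2/3})^3$.

\begin{lemma}\label{lem:search}
For $0<\alpha<\alpha'<1/2$ there is $c>0$ such that, for every odd $K$, there are $t$ and a $t$-step state $\psi$ with $\spr(\psi)\ge c\,\Lambda_\alpha^tK^{2-2\alpha'}$.
\end{lemma}

The proof, in Appendix~\ref{app:search}, exploits scale invariance, as does the algorithm of Carolan and Childs~\cite{CC26}.

\paragraph*{Changing the pairing.}
From now on $K$ is fixed and $N\to\infty$. Let $W:=\mathbb C^{K^2}$. In $(V\otimes V\otimes W)^{\otimes N}$, the factors $V$ form the \emph{input register} and the factors $W$ form the \emph{workspace}. The group $G:=S_N\times S_N$ acts on the input register by permuting $x$ and $y$ separately. Consider an operator $u=\sum_{\gamma\in G}\gamma\otimes u_\gamma$, with $u_\gamma$ acting on the workspace. We call it \emph{free} if $\sum_\gamma\varrho(\gamma)\otimes u_\gamma$ is a contraction for every unitary representation $\varrho$ of $G$. We will see that free operators cost no queries.

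We also need a low-degree approximation of the projection onto a tensor power. This tool appears in recent work in quantum information theory, for instance in~\cite[Lemma~29]{GJL26}. Let $k:=\lceil N^{2/3}\rceil$, let $\mathcal T_k$ be the Chebyshev polynomial, and put
\[
q(s):=\mathcal T_k\Big(\frac{N+1-2s}{N-1}\Big)\Big/\mathcal T_k\Big(\frac{N+1}{N-1}\Big).
\]
Then $q(0)=1$ and $|q(s)|\le e^{-\Omega(N^{1/6})}$ for $s\in[N]$. For a unit vector $\varphi\in V\otimes V\otimes W$, let $\mathsf E_i$ be the projection $I-\ket\varphi\bra\varphi$ on the $i$-th copy, and define
\begin{equation}\label{eq:Pi}
\Pi(\varphi):=q\Big(\sum_i\mathsf E_i\Big)=\sum_{S\subseteq[N],\,|S|\le k}q_{|S|}\prod_{i\in S}\mathsf E_i.
\end{equation}
Here $q_j$ is the $j$-th finite difference of $q$ at $0$, so $|q_j|\le2^j$. The operator $\Pi(\varphi)$ is a contraction, and it is within $e^{-\Omega(N^{1/6})}$ of the projection onto $\varphi^{\otimes N}$.

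The \emph{marginals} of a state are its two reduced states on the single factors $V$. The next lemma is proved in Appendix~\ref{app:convert}.

\begin{lemma}\label{lem:convert}
Let $\varphi,\varphi'\in V\otimes V\otimes W$ be unit vectors with the same marginals. There is a product $R$ of four free operators and four operators of the form~\eqref{eq:Pi} such that
\[
\norm{R\varphi^{\otimes N}-b\,\varphi'^{\otimes N}}\le e^{-\Omega(N^{1/6})}\qquad\text{for some }b\ge N^{-O(1)}.
\]
\end{lemma}

\begin{lemma}\label{lem:locate}
Fix $K$ and a nonzero $t$-step state $\psi$. The location problem has an algorithm with $tN+o(N)$ queries whose success probabilities satisfy $\sum_{x,y}p_{x,y}\ge\spr(\psi)^Ne^{-o(N)}$.
\end{lemma}
\begin{proof}
We represent a computation by its state when the input register starts in the uniform superposition $e_0^{\otimes N}$. Let $\iota:=K^{-1}\sum_{x,y}\ket{x,y}\otimes\ket{x,y}\in V\otimes V\otimes W$. If the workspace holds the output, the average success probability of a final state $\Psi$ is at least $|\langle\iota^{\otimes N},\Psi\rangle|^2$.

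\emph{Step 1: scaling.} This step is a minimization in the style of Kempf and Ness~\cite{KN79}. Let $D_j=D_j'\otimes D_j''$ for $j\in[t]$, where both factors are positive definite and diagonal in the Fourier basis. Put
\[
\Phi:=\norm{D_1Ae_0}\cdot\prod_{j=2}^t\norm{D_jAD_{j-1}^{-1}}\cdot\norm{D_t^{-1}\iota}.
\]
The $U_j$ commute with the $D_j$, so $\Phi\ge\norm{D_t\psi}\,\norm{D_t^{-1}\iota}$. Let $a_\xi$ and $b_\xi$ be the eigenvalues of $D_t'$ and $D_t''$. By H\"older's inequality,
\begin{equation}\label{eq:Phi}
\Phi^2\ge K^{-2}\sum_\xi|\psi_\xi|^2a_\xi^2b_{-\xi}^2\;\sum_\xi a_\xi^{-2}\;\sum_\xi b_{-\xi}^{-2}\ge K^{-2}\spr(\psi).
\end{equation}

The function $\Phi$ attains its minimum. To see this, rescale so that $\det D_j'=\det D_j''=1$. On each block $\{f_\xi\otimes f_\zeta:\xi+\zeta=\text{const}\}$, the operator $D_j$ then has an eigenvalue at least $1$. By~\eqref{eq:A}, all entries of $A$ within a block have modulus at least $1/K$. Hence $\Phi\ge K^{-t-1}\prod_j\norm{D_j^{-1}}$, and the sublevel sets are compact.

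Fix a minimizer. Let $\varphi_1'$, $B_j$, and $\varphi_{t+1}$ be $D_1Ae_0\otimes\ket0$, $D_jAD_{j-1}^{-1}$, and $D_t^{-1}\iota$, each scaled to norm $1$. Let $\omega_1'$ and $\omega_{t+1}$ be the reduced states of $\varphi_1'$ and $\varphi_{t+1}$ on $V\otimes V$. For $2\le j\le t$, let $\omega_j$ range over the density matrices supported on $\ker(I-B_j^*B_j)$, and let $\omega_j':=B_j\omega_jB_j^*$.

Replace $D_j$ by $e^{s\delta_j}D_j$, where $\delta_j=\delta_j'\otimes I+I\otimes\delta_j''$ is Hermitian and Fourier-diagonal. By first-order perturbation of the largest singular values, the right derivative of $\ln\Phi$ at $s=0$ is
\[
\max_{\omega_2,\dots,\omega_t}\ \sum_{j=1}^t\tr\big(\delta_j(\omega_j'-\omega_{j+1})\big).
\]
This is nonnegative for all $(\delta_j)$. The linear functionals of $(\delta_j)$ under the maximum form a compact convex set, so by separation one of them is zero. Average the corresponding $\omega_j$ over the cyclic shifts $\ket{x,y}\mapsto\ket{x+b,y+b}$. These shifts commute with $A$, $D_j$, $\delta_j$, $\omega_1'$, and $\omega_{t+1}$, so the functional stays zero and all marginals become Fourier-diagonal. Therefore $\omega_j'$ and $\omega_{j+1}$ have the same marginals for every $j\in[t]$.

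\emph{Step 2: an ideal computation.} For $2\le j\le t$, let $\varphi_j$ purify $\omega_j$, and let $\varphi_j':=B_j\varphi_j$, a unit vector. Let $R_j$ be given by Lemma~\ref{lem:convert} for the passage from $\varphi_j'$ to $\varphi_{j+1}$. All the $R_j$ and $B_j$ are contractions, so the errors are not amplified, and
\[
\big|\big\langle\varphi_{t+1}^{\otimes N},\,R_tB_t^{\otimes N}\cdots R_2B_2^{\otimes N}R_1\,\varphi_1'^{\otimes N}\big\rangle\big|\ge N^{-O(1)}.
\]
With $\tilde R_j:=(D_j^{-1})^{\otimes N}R_jD_j^{\otimes N}$, this reads
\begin{equation}\label{eq:ideal}
\big|\big\langle\iota^{\otimes N},\,\tilde R_tA^{\otimes N}\cdots\tilde R_1A^{\otimes N}(e_0\otimes\ket0)^{\otimes N}\big\rangle\big|\ge\Phi^NN^{-O(1)}.
\end{equation}
The conjugation leaves the free operators unchanged, since $D_j^{\otimes N}$ commutes with $G$.

A \emph{replacement} is an operator $\ket z\bra{z'}_S\otimes w$, where $S$ is a set of at most $k$ pairs, $z$ and $z'$ are values of these pairs, and $w$ is a contraction of the workspace. The $D_j$ do not depend on $N$. So by~\eqref{eq:Pi}, each conjugated $\Pi(\cdot)$ is a linear combination of replacements, with coefficients of total modulus $N^{O(k)}=e^{o(N)}$. Expand~\eqref{eq:ideal} and keep the best term. We get a product of $t$ layers $A^{\otimes N}$, $4t$ free operators, and $4t$ replacements, with success probability at least $\Phi^{2N}e^{-o(N)}$.

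The operator $\Theta^{\otimes N}$ commutes with $C^{\otimes N}$ and with free operators, and it commutes with replacements up to a phase. Substituting $C$ for $A$ thus changes the final state by a diagonal unitary on the input register. The success probability is unchanged.

\emph{Step 3: implementation.} Add $4tk$ spare pairs to the input, and enlarge $G$ accordingly. To perform a replacement, project $S$ onto the value $z'$, project $|S|$ unused spare pairs onto the value $z$, swap the two sets, and apply $w$. This gives the desired vector multiplied by $K^{-|S|}$, and leaves the spare pairs with a known value. The values of the unused spare pairs are guessed. The total loss is $e^{-o(N)}$.

The computation now consists of free operators and of operators that are diagonal on the input register. The latter are $t$ layers $C^{\otimes N}$ and projections that test $O(k)$ values in total. Where this computation has state $\Psi$, the actual algorithm will have state
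\[
J\Psi:=|G|^{-1/2}\sum_{\pi\in G}\pi\Psi\otimes\ket\pi,
\]
with the last register in its own memory. The initial state is $G$-invariant, so it needs no queries.

We have $J\gamma=\varrho(\gamma)J$ for the regular representation $\varrho(\gamma)\ket\pi=\ket{\pi\gamma^{-1}}$. Hence a free operator becomes the contraction $\sum_\gamma u_\gamma\otimes\varrho(\gamma)$, which does not touch the input. A diagonal operator $M$ becomes $\sum_\pi\pi M\pi^{-1}\otimes\ket\pi\bra\pi$, which makes the same queries at indices relabeled by $\pi$. Contractions and projections are carried out unitarily, with a failure flag. At the end we relabel the output by $\pi$.

This takes $tN+O(k)$ queries, and the bound follows from~\eqref{eq:Phi}. Every large number of pairs is covered by allowing $o(N)$ further spare pairs.
\end{proof}

\paragraph*{From locating to sorting.}
Fix $0<\alpha<1/2$, and let $Y(P):=\max_T\Lambda_\alpha^{-T}p_P(T)$. The next lemma shows that~\eqref{eq:master} is nearly attained for some $T$.

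\begin{lemma}\label{lem:Y}
For every $\eps>0$ there is $c>0$ such that $Y(P)\ge c^n|\Delta(P)|^{-\alpha-2\eps}$ for all $P$.
\end{lemma}
\begin{proof}
We may assume $\alpha+\eps<1/2$. Let $\beta:=1-\alpha-\eps$.

\emph{Antichains.} Write $Y_n$ for the value of $Y$ on an antichain of size $n$. A random relabeling turns average success probability into worst-case success probability, so we may take $\sigma$ uniform. By Lemma~\ref{lem:search} with $\alpha'=\alpha+\eps/2$, we can fix $K$, $t$, and $\psi$ with $\Lambda_\alpha^{-t}\spr(\psi)\ge e\,(2K)^{2\beta}$.

Let $n=2N$, and take the algorithm of Lemma~\ref{lem:locate}. Read an input $(x,y)$ as an assignment of the $n$ elements to $2K$ buckets, with element $i$ in bucket $2x_i+1$ and element $N+j$ in bucket $2y_j$. There are polynomially many vectors of bucket sizes. Hence for one of them, $(n_0,\dots,n_{2K-1})$, the sum of the $p_{x,y}$ is still at least $\spr(\psi)^Ne^{-o(N)}$. Note that all $n_b\le N$.

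Cut $\sigma$ into consecutive buckets of these sizes. Each assignment with these sizes has probability $\prod_bn_b!/n!$. Guess the last element of each nonempty bucket; this succeeds with probability at least $n^{-2K}$. If the guess is right and the assignment is of the form $(x,y)$, then every location query is a comparison. Run the location algorithm, then sort each bucket recursively. This shows that
\[
n!\,Y_n\ge(2K)^{\beta n}e^{n/2-o(n)}\prod_bn_b!\,Y_{n_b}.
\]
By convexity, $\prod_bn_b^{n_b}\ge(n/2K)^n$. For odd $n$, guessing the rank of one element gives $n!\,Y_n\ge(n-1)!\,Y_{n-1}$. It follows by induction that $n!\,Y_n\ge c_1^nn^{\beta n}$. Indeed, a small $c_1\in(0,1]$ covers the base cases, and for large $n$ the factor $e^{n/2-o(n)}$ absorbs the polynomial loss for odd $n$. Hence
\begin{equation}\label{eq:Yn}
Y_n\ge c_1^nn^{-(\alpha+\eps)n}.
\end{equation}

\emph{General posets.} For $j\ge0$, let $P_j:=\{i:2^{j-1}<\lambda_i\le2^j\}$. By~\eqref{eq:anti} and Dilworth's theorem, $P_j$ can be partitioned into at most $2^j$ chains. Cut the restriction of $\sigma$ to $P_j$ into consecutive blocks of size $2^j$, the last one possibly smaller. For each full block, guess how many elements it takes from each chain; there are at most $4^{2^j}$ choices. These guesses determine the blocks, which we sort using~\eqref{eq:Yn}.

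To merge the classes $P_j$, guess the class of each rank independently, choosing $j$ with probability $(1-2^{-\eps})2^{-\eps j}$. Altogether,
\[
Y(P)\ge\prod_j\Big(\tfrac14c_1(1-2^{-\eps})\,2^{-(\alpha+2\eps)j}\Big)^{|P_j|}.
\]
Finally, $\prod_j2^{j|P_j|}\le\prod_i(2\lambda_i)\le(2e)^n|\Delta(P)|$ by~\eqref{eq:lbn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Write $I:=\itlb(P)$, so that $n=o(I)$. Let $r_\alpha:=\cos(\pi\alpha)/(2\pi)$. A direct computation gives
\[
\frac d{d\alpha}\ln\Lambda_\alpha=\frac1{r_\alpha},\qquad\alpha-r_\alpha\ln\Lambda_\alpha=E(r_\alpha).
\]
For $r<1/(2\pi)$, the upper bound is~\eqref{eq:master} with $r_\alpha=r$. For larger $r$ it is trivial.

For the lower bound, fix $\alpha$ with $r_\alpha<r$, and let $T^*$ attain $Y(P)$. Since $\eps$ is arbitrary in Lemma~\ref{lem:Y},
\begin{equation}\label{eq:star}
\ln p_P(T^*)\ge T^*\ln\Lambda_\alpha-\alpha I-o(I).
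\end{equation}
Comparing this with~\eqref{eq:master} at any fixed $\alpha'$ gives
\[
(\alpha'-\alpha)I\le(\ln\Lambda_{\alpha'}-\ln\Lambda_\alpha)\,T^*+o(I).
\]
Letting $\alpha'$ approach $\alpha$ from both sides, we obtain $T^*/I\to r_\alpha$. So eventually $T^*\le\lfloor rI\rfloor$, and~\eqref{eq:star} yields $\ln p_P(\lfloor rI\rfloor)\ge-E(r_\alpha)I-o(I)$. It remains to let $r_\alpha$ increase to $\min(r,\frac1{2\pi})$ and use the continuity of $E$.
\end{proof}

\section*{Conclusion}

When $\itlb(P)=\omega(n)$, the best success probability with $r\cdot\itlb(P)$ comparisons is summarized below. The classical column follows from counting, and from running Fredman's algorithm with $\log_2|\Delta(P)|+2n$ comparisons~\cite{F76} while guessing the answers beyond the budget.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
& Classical & Quantum\\
\hline
Threshold for $r$ & $1/\ln2$ & $1/(2\pi)$\\
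Exponent below the threshold & $1-r\ln2$ & $E(r)$\\
Exponent as $r\to0$ & $1$ & $1/2$\\
\hline
\end{tabular}
\end{center}

Some hypothesis is necessary in Theorem~\ref{thm:exact}. For a series composition of $m$ two-element antichains, $p_P(T)\le2^{-m}\sum_{i\le T}\binom mi$~\cite{FGGS99b}, so the exponent tends to $1$ as $r\to0$.

We conjecture that the upper bound in Theorem~\ref{thm:exact} nevertheless holds for all posets, that is, that one can take $c(r)=E(r)$ in Theorem~\ref{thm:all}. We have shown that the best $c(r)$ has the same threshold as $E$ and the same limit at $0$. Its values in between remain open, and only posets with $\itlb(P)=O(n)$ can make them smaller than $E(r)$.

\appendix

\section{Proof of Lemma~\ref{lem:mult}}\label{app:mult}

The Hilbert transform is bounded on $L^2(\mathbb R,|t|^{-2\alpha}dt)$, with squared norm at most $\Lambda_\alpha$. This is classical (see~\cite{GK92}), and we recall how the constant arises.

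On the Fourier side, the Hilbert transform corresponds to $f\mapsto\sgn(x)f$, up to a phase. Let $\gamma:=1-2\alpha$. For a Schwartz function $f$, and for $\sgn(x)f$, the integral $\int|\hat f(t)|^2|t|^{-2\alpha}dt$ is a constant multiple of $\iint f(x)\overline{f(y)}|x-y|^{-\gamma}dx\,dy$. Put
\[
u_\pm(s):=e^{(1-\gamma/2)s}f(\pm e^s),\qquad k_0(s):=|2\sinh(s/2)|^{-\gamma},\qquad k_1(s):=(2\cosh(s/2))^{-\gamma}.
\]
Up to a constant, the double integral equals
\[
\int\Big(\hat k_0\,(|\hat u_+|^2+|\hat u_-|^2)+2\hat k_1\operatorname{Re}\big(\hat u_+\overline{\hat u_-}\big)\Big)\,d\tau.
\]
Since this form is nonnegative, $\hat k_0\ge0$. The function $k_1$ is analytic in the strip $|\operatorname{Im}s|<\pi$, and its boundary values satisfy $k_1(s+\ii\pi)+k_1(s-\ii\pi)=2\sin(\pi\alpha)k_0(s)$. Shifting the contour gives $\cosh(\pi\tau)\hat k_1(\tau)=\sin(\pi\alpha)\hat k_0(\tau)$. So $|\hat k_1|\le\sin(\pi\alpha)\hat k_0$, and changing the sign of $u_-$ multiplies the form by at most $\Lambda_\alpha$.

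Now consider multiplication by $\sgn(x_i-x_j)$. Up to a phase, it acts on $\hat f$ as the Hilbert transform along each line $t\mapsto\xi+t(\mathbf e_i-\mathbf e_j)$. On such a line, the weight in $\norm\cdot_F$ is a constant times $\sqrt{w_0w_1}$, where each of $w_0,w_1$ is either $1$ or a translate of $|t|^{-2\alpha}$. By the Stein--Weiss theorem~\cite{SW58}, an operator of norm at most $B$ on both $L^2(w_0)$ and $L^2(w_1)$ has norm at most $B$ on $L^2(\sqrt{w_0w_1})$. Integrating over the lines proves the lemma.\qed

\section{Proof of Lemma~\ref{lem:search}}\label{app:search}

Let $\beta:=1/2+\alpha'$ and $w(\xi):=\max(1,|\xi|)^{-\beta}$. Fix $\kappa>1$ with $\Lambda_\alpha<\kappa^2<\Lambda_{\alpha'}$. Write $K=2M+1$, represent $\mathbb Z_K$ by $\{-M,\dots,M\}$, and let $\theta:=\sum_\xi e^{\pi\ii\xi/K}w(\xi)e_\xi$. By~\eqref{eq:A},
\[
|(A\theta)_\xi|=|\Sigma(\xi-1/2)|,\qquad\text{where}\quad\Sigma(\eta):=\sum_{|\zeta|\le M}\frac{w(\zeta)}{K\sin(\pi(\eta-\zeta)/K)}.
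\]
The function $\Sigma$ is odd. For a half-integer $0<\eta\le M+1/2$,
\[
\Sigma(\eta)\ge\frac1\pi\sum_{|\zeta|\le M}\frac{w(\zeta)}{\eta-\zeta}\ge\frac1\pi\sum_{\zeta\in\mathbb Z}\frac{w(\zeta)}{\eta-\zeta}.
\]
Both inequalities follow by pairing $\zeta$ with $-\zeta$. The first uses that $1/\sin s-1/s$ is odd and increasing on $(-\pi,\pi)$. The second uses that $2\eta/(\eta^2-\zeta^2)<0$ for $\zeta>M$.

The right-hand side does not depend on $K$. After multiplication by $\eta^\beta$, it is a Riemann sum whose nodes $\zeta/\eta$ are symmetric about $1$. As $\eta\to\infty$, it therefore tends to
\[
\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{|s|^{-\beta}}{1-s}\,ds=\tan\frac{\pi\beta}2=\sqrt{\Lambda_{\alpha'}}.
\]
So there is $\xi_0$, independent of $K$, such that $|(A\theta)_\xi|\ge\kappa|\theta_\xi|$ for $|\xi|>\xi_0$. For $|\xi|\le\xi_0$, Equation~\eqref{eq:A} gives $b\,|(Ae_0)_\xi|\ge1\ge|\theta_\xi|$, where $b:=\pi(\xi_0+1)$. Hence there are diagonal contractions $U$ and $U_0$ with $\theta=\kappa^{-1}UA\theta+b\,U_0Ae_0$. Iterating,
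\[
\theta=b\sum_{t\ge1}\kappa^{1-t}\psi^{(t)},\qquad\psi^{(t)}:=(UA)^{t-1}U_0Ae_0,
\]
and each $\psi^{(t)}$ is a $t$-step state.

Let $\mu:=\max_t\Lambda_\alpha^{-t}\spr(\psi^{(t)})$. The maximum exists since $\spr(\psi^{(t)})\le K^2$. By subadditivity of $s\mapsto s^{2/3}$,
\[
K^{1-2\beta/3}\le\sum_\xi|\theta_\xi|^{2/3}\le(b\kappa)^{2/3}\mu^{1/3}\sum_{t\ge1}(\Lambda_\alpha/\kappa^2)^{t/3}.
\]
The series converges, so $\mu\ge cK^{3-2\beta}=cK^{2-2\alpha'}$.\qed

\section{Proof of Lemma~\ref{lem:convert}}\label{app:convert}

For a state $\omega$ on $V\otimes V$, let $\bar\omega$ be the average of $\omega^{\otimes N}$ under $G$. If $\omega$ is a product state, then $\bar\omega=\omega^{\otimes N}$. Write $\Fid(\rho,\rho'):=\norm{\sqrt\rho\sqrt{\rho'}}_1$ for the fidelity.

We first use the argument behind de Finetti reductions~\cite{CKR09,DSW16}. In the Hilbert--Schmidt inner product, $\sqrt{\bar\omega}$ is a unit vector of $\mathrm{Sym}^N(\mathrm{End}\,V)\otimes\mathrm{Sym}^N(\mathrm{End}\,V)$. This space has dimension $d\le(N+1)^{2K^2}$. For independent uniform unit vectors $X,Y\in\mathrm{End}\,V$, the projection onto $X^{\otimes N}\otimes Y^{\otimes N}$ has mean $I/d$. So one of these vectors has overlap at least $d^{-1/2}$ with $\sqrt{\bar\omega}$. By Uhlmann's theorem, the product state $\tau:=XX^*\otimes YY^*$ satisfies $\Fid(\bar\omega,\bar\tau)\ge d^{-1/2}$.

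Let $\rho_1,\rho_2$ be the marginals of $\omega$. Fidelity does not decrease under partial trace, so $\Fid(\rho_1,XX^*)^N$ and $\Fid(\rho_2,YY^*)^N$ are both at least $d^{-1/2}$. Hence $\Fid(\bar\tau,\overline{\rho_1\otimes\rho_2})\ge1/d$.

Apply this to the reduced states $\omega$ and $\omega'$ of $\varphi$ and $\varphi'$. We obtain a sequence
\[
\omega,\quad\tau,\quad\rho_1\otimes\rho_2,\quad\tau',\quad\omega'
\]
in which the averages of consecutive terms have fidelity at least $1/d$. Choose purifications $\chi_0=\varphi,\chi_1,\chi_2,\chi_3,\chi_4=\varphi'$ of its terms.

Let $J$ be the isometry $\Psi\mapsto|G|^{-1/2}\sum_\pi\pi\Psi\otimes\ket\pi$. The vectors $J\chi_l^{\otimes N}$ purify the averaged states. By Uhlmann's theorem, for each $l\in[4]$ there is a unitary $U=\sum_{\pi,\pi'}U_{\pi'\pi}\otimes\ket{\pi'}\bra\pi$ on the workspace and the last register such that $\langle J\chi_l^{\otimes N},UJ\chi_{l-1}^{\otimes N}\rangle\ge1/d$. The operator
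\[
u_l:=J^*UJ=\frac1{|G|}\sum_{\pi,\pi'}\pi'^{-1}\pi\otimes U_{\pi'\pi}
\]
is free, because in every unitary representation of $G$ the same formula is a compression of a unitary.

The vector $\Pi(\chi_l)u_l\chi_{l-1}^{\otimes N}$ is within $e^{-\Omega(N^{1/6})}$ of $b_l\chi_l^{\otimes N}$ for some $b_l\in[1/d,1]$. All the factors are contractions, so $R:=\Pi(\chi_4)u_4\cdots\Pi(\chi_1)u_1$ satisfies the lemma with $b\ge d^{-4}$.\qed

\end{document}
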